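\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\PP{{\mathcal P}}
\def\LL{{\mathcal L}}
\def\DD{{\mathcal D}}
\def\TT{{\mathcal T}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\rank}{rank}
\def\Ot{\Out^{\mathrm t}}

\title{Asymptotic dimension of automorphism groups\\ of relatively hyperbolic groups}
\author{Claude}
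\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study limits of trees with finite edge stabilizers and deduce that
$\Out(G)$ has finite asymptotic dimension when $G$ is a hyperbolic
group, with or without torsion, or a right-angled Artin group. In
particular, $\Out(G)$ is boundary amenable and satisfies the Novikov
conjecture for every hyperbolic group $G$.
\end{abstract}
\tableofcontents

\section{Introduction}

The {\it asymptotic dimension} of a countable group is the least $n$
such that, for every $r$, the group can be painted in $n+1$ colors so
that monochromatic chains with steps of length $\le r$ have uniformly
bounded diameter. This invariant is due to Gromov \cite{Gr}. It became
prominent when Yu \cite{Yu} proved the Novikov conjecture for groups
that have finite asymptotic dimension and a finite classifying space.
It is finite for hyperbolic groups \cite{Gr}, for arithmetic groups
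\cite{Ji}, and for groups that are hyperbolic relative to subgroups of
finite asymptotic dimension \cite{O1}.

Bestvina, Bromberg and Fujiwara \cite{BBF} added mapping class groups
to this list. If $G$ is a one-ended hyperbolic group then $\Out(G)$ is
built from mapping class groups and abelian groups \cite{Le}, so it too
has finite asymptotic dimension (see also \cite{HM}). For groups with
infinitely many ends there is no such description. The closest earlier
result is the theorem of Bestvina, Guirardel and Horbez \cite{BGH} that
$\Out(G)$ is {\it boundary amenable} when $G$ is a torsion-free
hyperbolic group, a toral relatively hyperbolic group, or a right-angled
Artin group. Boundary amenability is weaker than finite asymptotic
dimension \cite{HR}.

The authors of \cite{BGH} expect their theorem to hold with torsion,
and they deduce it for virtually torsion-free hyperbolic groups. This
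leaves a real gap. A recent preprint \cite{OA} constructs a hyperbolic
group that is not residually finite, and by \cite{KW} there is then
one that is not virtually torsion-free. So splittings over finite
groups have to be handled directly.

Let $\PP$ be a conjugation invariant family of subgroups of $G$. Write
$\Out(G,\PP)$ for the group of outer automorphisms that preserve each
conjugacy class in $\PP$, and $\Ot(G,\PP)$ for the subgroup of those
that agree on each $P\in\PP$ with some inner automorphism of $G$. We
prove:

\begin{main}
Let $G$ be hyperbolic relative to a family $\PP$, possibly empty, of
infinite finitely generated subgroups, and assume that the finite
subgroups of $G$ have bounded order. If $P$ and $\Inn(P)$ have finite
asymptotic dimension for all $P\in\PP$, then so does $\Ot(G,\PP)$. If
the groups $\Out(P)$ also have finite asymptotic dimension, then so does
$\Out(G,\PP)$.
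\end{main}

No geometry is required of the peripheral subgroups. They may be, for
example, the factors of a free product, and this is what allows an
induction over right-angled Artin groups.

\begin{cor}\label{c:examples}
The groups $\Out(G)$ and $\Aut(G)$ have finite asymptotic dimension if
$G$ is
\begin{enumerate}[(1)]
\item a hyperbolic group,
\item hyperbolic relative to virtually polycyclic subgroups, or
\item a right-angled Artin group.
\end{enumerate}
\end{cor}

By \cite{HR,Hi} we obtain the statement expected in \cite{BGH}.

\begin{cor}
For $G$ as in Corollary~\ref{c:examples}, every subgroup of $\Out(G)$
or $\Aut(G)$ is boundary amenable and satisfies the Novikov conjecture.
\end{cor}

Free groups, for which the dimension question is raised in \cite{BHW},
are a special case. They have no distinguished role in the proof.

Here is an informal outline. Suppose the elements of a group $\Gamma$
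can be given labels so that:
\begin{enumerate}[(i)]
\item a ball of large radius sees a number of labels that is bounded
independently of the radius;
\item the elements with a given label lie in boundedly many cosets of
subgroups whose dimension is already known.
\end{enumerate}
Then $\Gamma$ has finite asymptotic dimension. We find such labels only
near certain compact subsets of a boundary of $\Gamma$. This is enough,
because:
\begin{enumerate}[(i)]\setcounter{enumi}{2}
\item countably many compact sets can share one palette of colors, and
what their neighborhoods leave uncovered is again compact.
\end{enumerate}

Think first of a mapping class group, whose boundary points are
measured laminations. A closed leaf or an essential complementary
subsurface serves as a label, and the laminations that have one form a
countable union of compact sets. By (iii) it remains to deal with a
compact set of filling laminations. There the label is an initial
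segment of a separatrix. The Euler--Poincar\'e formula gives (i). The
segment returns close to itself and can be closed up to a curve, which
gives (ii).

This last step resembles one in the proof by Bestvina and Feighn
that the complex of free factors is hyperbolic \cite[Section~6]{BF}.
They locate a marked graph relative to a distant folding path by a
segment of definite length, and they close such a segment up to a
conjugacy class that is short in the marked graph. We also record a
marking by a segment in a distant tree and close the segment up. The
new point is that all markings in a large ball give {\it exactly} the
same few segments.

The table shows how the surface picture translates.

\medskip
\begin{center}
\begin{tabular}{|r|l|}
\hline
Surfaces & Splittings over finite groups\\
\hline\hline
Euler characteristic & the number $-\kappa$\\ \hline
measured lamination & limit tree\\ \hline
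closed leaf & edge, or wall\\ \hline
complementary subsurface & point group\\ \hline
Euler--Poincar\'e formula & index inequality\\ \hline
separatrix & ray leaving a vertex or an axis\\ \hline
closed curve & loxodromic conjugacy class\\ \hline
\end{tabular}
\end{center}
\medskip

Several ideas are borrowed. The induction through stabilizers of
objects attached to limit trees is the scheme of \cite{BGH}; compare
also \cite{BaB}. The principle that finitely many germs in a tree
determine what is seen at small scales appears in \cite{BGH} as the
factorization lemma. Step (iii) is modeled on the sum theorems of
dimension theory, which were applied to spaces of trees in \cite{BHW}.
Condition (i) is the way tight geodesics are used in \cite{BeF}. The
index inequality and its proof extend those of Gaboriau and Levitt
\cite{GaL} for free groups and of Horbez \cite{Ho} for free products.

Section~\ref{s:review} collects the results that we quote.
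Section~\ref{s:colors} makes (i)--(iii) precise. The index inequality
is proved in Section~\ref{s:index} and applied to limit trees in
Section~\ref{s:limits}. The labels by segments are constructed in
Section~\ref{s:closing}. Section~\ref{s:stab} sets up the induction and
bounds the dimensions of stabilizers, and Section~\ref{s:end} finishes
the proofs. A reader who wants the shape of the argument first can take
Proposition~\ref{index}(index inequality) and
Proposition~\ref{closing}(closing up) on trust.

\section{Review}\label{s:review}

\noindent{\bf Asymptotic dimension.}
We give a countable group $\Gamma$ a right invariant metric with finite
balls. The $R$-ball about $g$ is then $B_Rg$, where $B_R$ is the
$R$-ball about $1$. An {\it $r$-chain} is a finite sequence with
consecutive terms at distance $\le r$. An {\it $(N,r,D)$-coloring} of
$X\subset\Gamma$ is a coloring with $N$ colors in which monochromatic
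$r$-chains have diameter $\le D$. We omit $D$ when its value is
unimportant. Thus $\asdim X<N$ means that $X$ has an $(N,r)$-coloring
for every $r$.

The number $\asdim\Gamma$ does not depend on the metric. It does not
increase on passing to subgroups, is unchanged by passing to a subgroup
of finite index or a quotient by a finite subgroup, and is subadditive
in extensions \cite{DS}. The fundamental group of a finite graph of
finitely generated groups of dimension $\le a$ has dimension $\le a+1$
\cite{BD}. The next lemma underlies the finite union theorem of
\cite{BD}.

\begin{lemma}\label{union}
If $X$ has an $(N,r,D)$-coloring and $X'$ has an
$(N,D+2r,D')$-coloring, then $X\cup X'$ has an
$(N,r,D'+2D+2r)$-coloring.
\end{lemma}

\begin{proof}
Use the second coloring on $X'$ and the first elsewhere. The points of
a monochromatic $r$-chain that lie in $X'$ form a $(D+2r)$-chain. If
there are any, every other point of the chain is within $D+r$ of one of
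them.
\end{proof}

\noindent{\bf Trees.}
A {\it tree} is an $\R$-tree with an isometric action; see
\cite{CM,Be}. Translation length is denoted $\|\gamma\|$. A finitely
generated group of elliptic isometries has a fixed point, and so has
one in every invariant subtree. If there are hyperbolic elements, the
union of their axes is the smallest invariant subtree. We call the tree
{\it minimal} when it equals this union. A {\it direction} at $x$ is a
component of the complement of $x$, and $x$ is a {\it branch point} if
it has at least three directions. Finitely many isometries that fix $x$
and a direction at $x$ fix a common arc. Arcs and tripods are
nondegenerate, and their stabilizers are pointwise stabilizers.

We say that $\gamma$ {\it shifts} a subarc $J$ of a segment $I$ {\it
along $I$} if it maps $J$ into $I$ preserving orientation. Then either
$\gamma$ fixes $J$, or $\gamma$ is hyperbolic, its axis contains $J$,
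and it moves $J$ by $\|\gamma\|$.

\begin{convention}
From now on $G$ is finitely generated and its finite subgroups have
order $\le M$. In particular, every infinite subgroup contains an
infinite finitely generated subgroup. We put $\mu=1/M!$ and
$1/\infty=0$. The rank of a group is its least number of generators. An
action on a graph is {\it cofinite} if the quotient is finite.
\end{convention}

\noindent{\bf Finite splittings.}
A {\it finite splitting} of $G$ is a simplicial $G$-tree $S$, minimal
or a point, with finite edge stabilizers and no inversions. It is
cofinite and its vertex groups are finitely generated. Its {\it
peripheral family} $\A$ consists of the infinite vertex stabilizers.
An element is {\it loxodromic} if it is hyperbolic in $S$, that is, if
it has infinite order and lies in no member of $\A$. An infinite
subgroup fixes at most one point of $S$. It follows that a subgroup
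with no loxodromic element fixes a vertex. For any other subgroup $H$
we write $S_H$ for its minimal subtree.

The stabilizer $E(u)$ of the axis of a loxodromic element $u$ is
virtually cyclic, and it is the commensurator of $\langle u\rangle$. A
subgroup is {\it elementary} if it is virtually cyclic (possibly
finite) or contained in a peripheral subgroup. A subgroup is
nonelementary exactly when it contains two loxodromic elements with
different axes.

\begin{lemma}\label{periodic}
Let $u$ be loxodromic with axis $Y$ and let $\gamma\in G$. If
$Y\cap\gamma Y$ has length $>M\|u\|$, then $\gamma\in E(u)$.
\end{lemma}

\begin{proof}
Choose $u'=\gamma u^{\pm1}\gamma^{-1}$ translating the overlap in the
same direction as $u$. The elements $u^{-j}u'^j$, $0\le j\le M$, fix a
common arc, so two of them are equal. Thus $u$ and $u'$ have a common
nontrivial power, and hence the same axis.
\end{proof}

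Call a leaf of a finite graph of groups $\Lambda$ {\it even} if its
group has a subgroup of index two containing the incident edge group.
If there are $t$ even leaves, the fundamental group maps onto
$(\Z/2)^{b_1(\Lambda)+t}$, where $b_1$ refers to the underlying graph.
So
\begin{equation}\label{e:leaves}
b_1(\Lambda)+t\le\rank\pi_1(\Lambda).
\end{equation}

For a family $\PP$ and a subgroup $H$, let $\PP|H$ be the set of
members of $\PP$ contained in $H$. Conjugacy classes are denoted by
square brackets.

\begin{lemma}\label{restrict}
Let $\PP$ consist of infinite subgroups, and let $H$ be an infinite
point stabilizer in a $G$-tree with finite arc stabilizers. Restriction
defines a homomorphism from the stabilizer of $[H]$ in $\Ot(G,\PP)$ to
$\Ot(H,\PP|H)$.
\end{lemma}

\begin{proof}
If $H\cap\gamma^{-1}H\gamma$ is infinite then $\gamma\in H$. So $H$ is
its own normalizer and restriction to $\Out(H)$ is well defined. If an
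automorphism preserving $H$ is conjugation by $\gamma$ on some
$P\in\PP|H$, the same remark gives $\gamma\in H$.
\end{proof}

\noindent{\bf Relative hyperbolicity.}
Let $G$ be hyperbolic relative to $\PP$, a union of finitely many
conjugacy classes of infinite finitely generated subgroups. Elementary
subgroups are defined as above, using $\PP$. The following facts can be
found in \cite{Bo,O3,GL1}. Members of $\PP$ are their own normalizers.
An infinite elementary subgroup lies in a unique maximal one, which
contains its centralizer. A nonelementary subgroup has finite center
and contains a nonabelian free group.

A finite splitting makes $G$ hyperbolic relative to $\A$ \cite{Bo}. If
$c$ is loxodromic, $G$ is also hyperbolic relative to $\A$ together
with the conjugates of $E(c)$ \cite{O2}. These two structures have the
same elementary subgroups.

The group $G$ is {\it one-ended relative to $\PP$} if every finite
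splitting in which the members of $\PP$ fix vertices is a point. In
general, Linnell's accessibility theorem \cite{Li} provides a {\it
Stallings--Dunwoody splitting relative to $\PP$} (see \cite{GL1,GL2}).
This is a finite splitting in which the members of $\PP$ fix vertices
and each infinite vertex group $B$ is one-ended relative to $\PP|B$.
Each such $B$ is hyperbolic relative to $\PP|B$
\cite[Section~3]{GL1}. The peripheral family $\B$ is the same for any
two such splittings, since the vertex groups of each fix vertices of
the other. Thus a finite index subgroup of $\Ot(G,\PP)$ preserves every
class in $\B$, and Lemma~\ref{restrict} gives
\begin{equation}\label{e:reduce}
\asdim\Ot(G,\PP)\le\asdim\Ot(G,\B)+
\sum_{[B]\subset\B}\asdim\Ot(B,\PP|B).
\end{equation}
An elementary $B\in\B$ belongs to $\PP$ or is virtually cyclic, and it
contributes $0$ to the sum.

\medskip
\noindent{\bf The one-ended case.}
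For a compact hyperbolic $2$-orbifold $\Sigma$, let $\Mod(\Sigma)$ be
the group of outer automorphisms of $\pi_1\Sigma$ that preserve the set
of boundary subgroups. It has finite asymptotic dimension. Indeed, take
a characteristic finite cover by an orientable surface $\Sigma_0$. The
preimage of $\Mod(\Sigma)$ in $\Aut(\pi_1\Sigma)$, modulo conjugations
by $\pi_1\Sigma_0$, maps onto $\Mod(\Sigma)$ with finite kernel and
embeds in $\Mod(\Sigma_0)$. Now apply \cite{BBF}.

The following theorem is due to Guirardel and Levitt
\cite[Section~3.3 and Theorem~4.3]{GL1}.

\begin{thm}\label{jsj}
Let $B$ be nonelementary, and hyperbolic and one-ended relative to
$\PP$. Then $B$ is the fundamental group of a finite bipartite graph of
groups $\Lambda$, minimal or a point, with infinite edge groups and
vertex set $V_0\sqcup V_1$, such that:
\begin{itemize}
\item The groups $B_v$, $v\in V_1$, are pairwise nonconjugate maximal
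elementary subgroups. The groups $B_w$, $w\in V_0$, are nonelementary.
\item For certain $w\in V_0$, called QH vertices, $B_w$ maps with
finite kernel onto the fundamental group of a compact hyperbolic
$2$-orbifold $\Sigma_w$, and meets each member of $\PP$ in a virtually
cyclic group.
\item A finite index subgroup of $\Ot(B,\PP)$ maps to
$\prod_{w\ \mathrm{QH}}\Mod(\Sigma_w)$, and the kernel is virtually
contained in the group of twists $\TT$ of $\Lambda$.
\end{itemize}
\end{thm}

By \cite[Proposition~3.1]{Le}, $\TT$ is the product of the centralizers
$Z_{B_v}(B_e)$, over all edges $e$ and their endpoints $v$, modulo the
diagonally embedded centers of all vertex and edge groups. If $e$ joins
$w\in V_0$ to $v\in V_1$, the centralizer of $B_e$ lies in $B_v$, so
$Z_{B_w}(B_e)=Z(B_e)$. The edge relations eliminate these factors. The
groups $Z(B_w)$ are finite. So $\TT$ is the quotient by a finite group
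of the product of the groups
$$\TT_v=\Big(\prod_{e\ni v}Z_{B_v}(B_e)\Big)\Big/Z(B_v),\qquad v\in V_1.$$
Hence
\begin{equation}\label{e:oneended}
\asdim\Ot(B,\PP)\le\sum_{w\ \mathrm{QH}}\asdim\Mod(\Sigma_w)
+\sum_{v\in V_1}\asdim\TT_v.
\end{equation}
The group $\TT_v$ maps to $\Inn(B_v)$ with kernel contained in
$B_v^{\deg v-1}$. If $a\ge1$ bounds the dimensions of $P$ and $\Inn(P)$
for all $P\in\PP$, then $\asdim\TT_v\le a\deg v$, and the right side of
(\ref{e:oneended}) is finite.

\section{Detecting finite dimension at infinity}\label{s:colors}

In this section $\Gamma$ is any countable group. Our boundary is the
compact space $\beta\Gamma$ of ultrafilters on $\Gamma$, with the
action induced by left multiplication. For $X\subset\Gamma$ the set of
ultrafilters containing $X$ is clopen, and these sets form a basis. We
call $X$ a {\it neighborhood} of $K\subset\beta\Gamma$ if $X\in\omega$
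for all $\omega\in K$.

\begin{definition}
For closed $K\subset\beta\Gamma$, let $\col(K)$ be the least $N$ such
that, for every $r$, some neighborhood of $K$ has an $(N,r)$-coloring.
\end{definition}

The neighborhood may depend on $r$. Note that
$\col(\beta\Gamma)=\asdim\Gamma+1$.

\begin{prop}[addition]\label{addition}
Let $K_1,K_2,\dots$ be closed subsets of a closed set $K$, with
$\col(K_i)\le N$. Suppose that $\col(K')\le N'$ for every closed
$K'\subset K\setminus\bigcup K_i$. Then $\col(K)\le N+N'$.
\end{prop}

\begin{proof}
Fix $r$. We choose neighborhoods $X_i$ of $K_i$ so that each
$X_1\cup\dots\cup X_i$ has an $(N,r)$-coloring. If this coloring has
diameter bound $D_i$, take $X_{i+1}$ with an $(N,D_i+2r)$-coloring and
apply Lemma~\ref{union} to continue.

The set $K'$ of those $\omega\in K$ that contain no $X_i$ is closed and
misses every $K_i$. Let $X'$ be a neighborhood of $K'$ with an
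$(N',r)$-coloring. Every $\omega\in K$ contains $X'$ or some $X_i$. By
compactness $X'\cup X_1\cup\dots\cup X_m$ is a neighborhood of $K$ for
some $m$. Use $N'$ colors on $X'$ and $N$ other colors on the rest.
\end{proof}

\begin{prop}[labels]\label{labels}
Let $K$ be closed and let $q,N$ be positive integers. Suppose that for
every $R$ there are a neighborhood $X$ of $K$, a function $\lambda$ on
$X$, and a finite list of subgroups $\Delta_1,\dots,\Delta_m$ of
dimension $<N$, with repetitions allowed, such that:
\begin{enumerate}[(i)]
\item $\lambda$ takes at most $q$ values on $X\cap B_Rg$, for each
$g\in X$;
\item each fiber of $\lambda$ lies in a set of the form
$\Delta_1g_1\cup\dots\cup\Delta_mg_m$.
\end{enumerate}
Then $\col(K)\le qN$.
\end{prop}

\begin{proof}
Given $r$, take $R=qr$. For $g\in X$ put
$F_j(g)=\lambda(X\cap B_{jr}g)$. The sets
$F_0(g)\subset\dots\subset F_q(g)$ have between $1$ and $q$ elements,
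so there is a least $j<q$ with $F_j(g)=F_{j+1}(g)$. This partitions $X$
into sets $X_0,\dots,X_{q-1}$. If $g,g'\in X_j$ are at distance $\le r$
then $F_j(g)\subset F_{j+1}(g')=F_j(g')$, and by symmetry equality
holds. So each class of points of $X_j$ joined by $r$-chains in $X_j$
lies within $R$ of a single fiber.

The set $B_R\Delta_ig_i$ is isometric to $B_R\Delta_i$, which has
dimension $<N$. Applying Lemma~\ref{union} $m-1$ times, we give each
class an $(N,r,D)$-coloring with $D$ independent of the class. Thus
each $X_j$ has an $(N,r)$-coloring. Use different colors for different
$j$.
\end{proof}

\begin{cor}\label{orbit}
Let $z$ be a point of a $\Gamma$-set whose stabilizer $\Gamma_z$ has
dimension $<N$. Suppose $K$ is closed and, for each $\omega\in K$, the
set $\{s^{-1}z\mid s\in\Gamma,\ s\omega\in K\}$ has at most $q$
elements. Then $\col(K)\le qN$.
\end{cor}

\begin{proof}
Put $\lambda(g)=g^{-1}z$, so that the fibers are right cosets of
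$\Gamma_z$. If $s_0,\dots,s_q\in B_R$ and the points $s_j^{-1}z$ are
distinct, then $K\cap\bigcap_js_j^{-1}K=\emptyset$. There are finitely
many such tuples, so by compactness the same holds with $K$ replaced by
some clopen set containing it. The corresponding $X\subset\Gamma$
satisfies (i).
\end{proof}

\section{Counting directions}\label{s:index}

Fix a finite splitting $S$ of $G$ with peripheral family $\A$. If
$H<G$ fixes a vertex, put $\kappa(H)=-1/|H|$. Otherwise put
\begin{equation}\label{e:kappa}
\kappa(H)=\sum_{v\in S_H/H}\Big(\frac12\sum_{e}\frac1{|H_e|}-\frac1{|H_v|}\Big),
\end{equation}
where $v$ runs over orbits of vertices and $e$ over $H_v$-orbits of
edges of $S_H$ at $v$. The term of $v$ vanishes if $v$ has valence $2$
in $S_H$, and otherwise it is at least $\frac16\sum_e1/|H_e|$. Thus
$\kappa(H)=-1/|H|$ when $H$ is elementary, and $0<\kappa(H)\le\infty$
when it is not. We abbreviate $\kappa(G)$ to $\kappa$.

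\begin{lemma}\label{kappa}
\begin{enumerate}[(1)]
\item If $H$ acts cofinitely on a subtree $Y\subset S$, then
$$\kappa(H)=\sum_{e\in Y/H}\frac1{|H_e|}-\sum_{v\in Y/H}\frac1{|H_v|}\in\mu\Z.$$
\item If $H$ fixes no vertex and $\kappa(H)<\infty$, then $H$ acts
cofinitely on $S_H$.
\item If $t<\kappa(H)$, there is a finitely generated $H_0<H$ such that
$\kappa(H')>t$ whenever $H_0<H'<H$.
\item The number $k$ of conjugacy classes in $\A$ is at most
$\max(1,6M\kappa)$. The rank of $G$ is bounded in terms of $M$,
$\kappa$ and the ranks of the members of $\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): This is clear if $Y$ is $S_H$ or a vertex. In general $Y$ contains
an invariant subtree of this kind. Each vertex outside it has the same
stabilizer in $H$ as the first edge leading toward it, and their terms
cancel.

(2) and (4): These are clear for a point or a line. Otherwise there are
at most $6M\kappa(H)$ orbits of oriented edges issuing from branch
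points of $S_H$, and every axis passes through branch points. This
gives (2). For $H=G$, erase those vertices of valence $2$ whose
stabilizer does not exchange the two edges. The quotient graph now has
at most $6M\kappa$ edges, and infinite vertex groups occur only at
branch points. This gives (4).

(3): If $H$ fixes a vertex, take $H_0=H$ when $H$ is finite and any
infinite $H_0$ otherwise. If $H$ fixes no vertex, choose finitely many
vertices and edges whose contributions to (\ref{e:kappa}) exceed $t$.
Let $H_0$ contain their finite stabilizers, an infinite subgroup of
each of their infinite stabilizers, and elements whose axes cover them.
They then contribute as much to $\kappa(H')$ as to $\kappa(H)$, and all
remaining contributions are nonnegative.
\end{proof}

The {\it index} of a point $x$ in a minimal $G$-tree is
$$i(x)=2\kappa(G_x)+\sum_d\frac1{|G_d|},$$
where $d$ runs over the $G_x$-orbits of directions at $x$. If $G_x$ is
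finite and $x$ has $n$ directions, then $i(x)=(n-2)/|G_x|$. So
$i(x)\ge0$ in all cases.

\begin{prop}[index inequality]\label{index}
Let $T$ be a minimal $G$-tree with elementary arc stabilizers, in which
each vertex group of $S$ fixes a point. Assume either that $T$ is
simplicial, or that its arc stabilizers meet the vertex groups of $S$
in finite groups. Then
$$\sum_{x\in T/G}i(x)\le2\kappa.$$
\end{prop}

\begin{proof}
Let $x_1,\dots,x_m$ lie in distinct orbits. For each $j$ take a
finitely generated $H_j<G_{x_j}$ and a finite set $D_j$ of directions
at $x_j$ in distinct $G_{x_j}$-orbits. By Lemma~\ref{kappa}(3) it
suffices to find groups $H_j<H_j'<G_{x_j}$ with
\begin{equation}\label{e:goal}
\sum_j\Big(2\kappa(H'_j)+\sum_{d\in D_j}\frac1{|G_d|}\Big)\le2\kappa.
\end{equation}

{\it Step 1: a family of subtrees.} Choose a finite set
$\Phi\subset G$ that contains generators of every $H_j$, such that
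$\Phi x_1$ meets every direction in $D_j$ and at least two directions
at each $x_j$. This is possible because $T$ is the convex hull of
$Gx_1$. Put $Q=\{x_1,\dots,x_m\}\cup\Phi x_1$. Choose a finite subtree
$C\subset S$ with $GC=S$ and $C\cap\gamma C\ne\emptyset$ for all
$\gamma\in\Phi$. For a cell $\sigma$ of $S$, let $K_\sigma\subset T$ be
the convex hull of
$$Q_\sigma=\bigcup\{\gamma Q\mid\sigma\subset\gamma C\}.$$
This family is equivariant, and $K_e\subset K_v$ when $v$ is an
endpoint of $e$.

We claim that $K_\sigma$ has a cofinite $G_\sigma$-invariant simplicial
structure with a fixed vertex. The set $Q_\sigma$ is a finite union of
orbits $G_\sigma y_l$. Let $o\in T$ be fixed by $G_\sigma$, and
consider the tree $\bigcup_lG_\sigma[o,y_l]$. The overlaps
$[o,y_l]\cap\gamma[o,y_{l'}]$, $\gamma\in G_\sigma$, have only finitely
many lengths. This is clear if $T$ is simplicial. In the other case the
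stabilizer in $G_\sigma$ of a direction at $o$ is locally finite, hence
finite, so only finitely many $\gamma$ give a nondegenerate overlap.
Take as vertices $o$ and the points whose distance from $o$ is one of
these lengths or one of the numbers $d(o,y_l)$. Then $K_\sigma$ is an
invariant subcomplex, and its vertex nearest to $o$ is fixed. This
proves the claim.

For $x\in K_\sigma$ define
$$w(\sigma,x)=\sum_d\frac1{|G_\sigma\cap G_d|}-\frac2{|G_\sigma\cap G_x|},$$
where $d$ runs over the $(G_\sigma\cap G_x)$-orbits of directions of
$K_\sigma$ at $x$. This weight vanishes unless $x$ is a vertex. The
cancellation used in Lemma~\ref{kappa}(1) shows that
\begin{equation}\label{e:weights}
\sum_{x\in K_\sigma/G_\sigma}w(\sigma,x)=-\frac2{|G_\sigma|}.
\end{equation}

{\it Step 2: two forests.} The pairs $(\sigma,x)$ with $x\in K_\sigma$
are the cells of a graph, in which $(e,x)$ joins $(v,x)$ to $(v',x)$ if
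$e$ joins $v$ to $v'$. Let $\LL$ be a cofinite $G$-invariant subgraph
containing $C\times Q$ and all cells of nonzero weight. In the same way
form a graph $\DD$ from the pairs $(\sigma,d)$, where
$(\sigma,x)\in\LL$ and $d$ is a direction of $K_\sigma$ at $x$. It is
cofinite and maps to $\LL$. On a component of either graph the second
coordinate is constant. So the component is a copy of a subtree of $S$,
on which its stabilizer acts cofinitely.

Add the numbers $(-1)^{\dim\sigma}w(\sigma,x)$ over the orbits of cells
of $\LL$. By (\ref{e:weights}) the total is $2\kappa$. Now group the
terms by components and use Lemma~\ref{kappa}(1). The stabilizer of a
component $L'$ of $\DD$ fixes a direction. Its finitely generated
subgroups fix arcs, so it is elementary and
$-\kappa(G_{L'})=1/|G_{L'}|$. Therefore
\begin{equation}\label{e:total}
2\kappa=\sum_L\Big(2\kappa(G_L)+\sum_{L'}\frac1{|G_{L'}|}\Big),
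\end{equation}
where $L$ runs over the orbits of components of $\LL$, and $L'$ over
the $G_L$-orbits of components of $\DD$ above $L$.

{\it Step 3: signs.} Let $L_j$ be the component containing
$C\times\{x_j\}$ and put $H_j'=G_{L_j}$. Our choice of $C$ gives
$H_j<H_j'<G_{x_j}$. Each $d\in D_j$ gives a component above $L_j$ whose
stabilizer lies in $G_d$, and these components are in distinct orbits.
So the term of $L_j$ in (\ref{e:total}) is at least the $j$th term of
(\ref{e:goal}).

It remains to see that every term of (\ref{e:total}) is nonnegative.
This is clear if $G_L$ is infinite. If $G_L$ is finite, we need two
components above $L$. Let $(v,x)$ be a vertex of $L$. If $x\notin Q_v$
then $K_v$ has two directions at $x$, and we are done. Otherwise $L$
contains a translate of $C\times\{y\}$ with $y\in Q$. When
$y=\gamma x_1$ with $\gamma\in\Phi$, the set $C\times\{y\}$ meets
$\gamma L_1$. Thus in every case $L$ is a translate of some $L_j$, and
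there are two components above it by the choice of $\Phi$.
\end{proof}

For a simplicial tree $T$ without inversions the inequality reads
\begin{equation}\label{e:simplicial}
\sum_{v\in T/G}\kappa(G_v)+\sum_{e\in T/G}\frac1{|G_e|}\le\kappa.
\end{equation}

\begin{definition}
A minimal $G$-tree is {\it very small} if the vertex groups of $S$ fix
points, tripod stabilizers are finite, and every infinite arc
stabilizer is virtually cyclic and contains a loxodromic element. A
{\it point group} is an infinite point stabilizer in a very small tree
with finite arc stabilizers.
\end{definition}

Proposition~\ref{index} applies to every very small tree.

\begin{cor}\label{branch}
A very small tree has at most $2\kappa/\mu$ orbits of branch points.
\end{cor}

\begin{proof}
Indices are finite and lie in $\mu\Z$, so it suffices to show that
$i(x)>0$ at a branch point. This is clear unless $G_x$ is infinite and
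elementary and all directions at $x$ have infinite stabilizers. In that
case each of these stabilizers contains a loxodromic element. So $G_x$
is virtually cyclic, and some loxodromic element fixes three
directions. It then fixes a tripod, which is impossible.
\end{proof}

\begin{cor}\label{point}
Let $T$ be very small with finite arc stabilizers and let $H=G_x$ be
infinite.
\begin{enumerate}[(1)]
\item We have $0\le\kappa(H)<\kappa$, and $T$ has at most $2M\kappa$
orbits of points with infinite stabilizer.
\item $H$ is finitely generated. Either $H\in\A$, or $S_H$ is a finite
splitting of $H$ with peripheral family $\A|H$.
\item If $H'$ is a point group properly containing $H$, then
$\kappa(H)<\kappa(H')$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) follows from $i(x)\ge2\kappa(H)+1/M$. An infinite group fixes at
most one point of $T$, so each $A\in\A$ lies in $H$ or meets it in a
finite group. Together with Lemma~\ref{kappa}(2) this gives (2). In (3)
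the group $H'$ has no fixed point in $T$. Its minimal subtree contains
a point fixed by $H$, which must be $x$. Apply (1) to this subtree,
with $(H',S_{H'})$ in place of $(G,S)$.
\end{proof}

\section{Limit trees}\label{s:limits}

In this section and the next, $\kappa>0$ and $\Gamma=\Ot(G,\A)$.
Represent each $g\in\Gamma$ by an automorphism $\phi_g$. Let $S_g$ be
the tree $S$, with edges of length $1$, on which $\gamma$ acts as
$\phi_g^{-1}(\gamma)$. All the $S_g$ have the same loxodromic elements
and the same groups $E(u)$. Fix a finite generating set of $G$. Let
$|g|>0$ be the minimum over $S_g$ of the largest displacement by a
generator, and let $p_g$ be a point where it is attained. For fixed
$s\in\Gamma$ the ratio $|sg|/|g|$ is bounded above and away from $0$.

For $\omega\in\beta\Gamma$ let $(\hat T_\omega,p)$ be the ultralimit of
the pointed trees $(\frac1{|g|}S_g,p_g)$. This is the construction of
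Bestvina and Paulin; see \cite{Be}. Limits, $o(\cdot)$ and ``almost all
$g$'' refer to $\omega$. Every point of $\hat T_\omega$ is moved at
least $1$ by some generator, so there is a minimal subtree $T_\omega$.
For $\alpha,\beta\in G$, the numbers $d(\alpha p,\beta p)$ and
$\|\alpha\|$ are limits of bounded functions of $g$. Hence they are
continuous in $\omega$.

Fix conjugate loxodromic elements $h,h'$ with different axes. By
Lemma~\ref{periodic}, the set of points of $S_g$ moved at most $D$ by
both has diameter $\le(M+1)D$. So all basepoints with displacements
$O(|g|)$ give the same ultralimit. In particular, $T_{s\omega}$ is a
rescaled copy of $T_\omega$ on which $\gamma$ acts as
$\phi_s^{-1}(\gamma)$.

\begin{lemma}\label{limit}
The tree $T_\omega$ is very small and is not a line. It is the convex
hull of $Gp$. Each $A\in\A$ fixes exactly one point of $\hat T_\omega$.
\end{lemma}

\begin{proof}
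The vertex groups of $S$ are finitely generated and their elements are
elliptic in every $S_g$, so they fix points of $T_\omega$. Suppose that
$H$ fixes an arc of $\hat T_\omega$, the limit of arcs $J_g$. An
element of $H$ that is not loxodromic fixes the middle third of $J_g$
for almost all $g$. So $|H|\le M$ if $H$ has no loxodromic element.
This proves the last assertion. If $u\in H$ is loxodromic, then
$\|u\|=o(|g|)$ in $S_g$, and the axis of $u$ passes within $o(|g|)$ of
both ends of $J_g$. In particular $u$ cannot fix a tripod. Every
$\gamma\in H$ moves the ends of $J_g$ by $o(|g|)$, so $H<E(u)$ by
Lemma~\ref{periodic}. Thus $T_\omega$ is very small. If it were a line,
$G$ would be an extension of a virtually abelian group by a virtually
cyclic one. But $G$ contains a nonabelian free group.

If $p\notin T_\omega$, move $p$ slightly toward $T_\omega$. The axis or
fixed set of each generator meets $T_\omega$, so this decreases the
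displacement of every generator that moves $p$. The largest
displacement drops below $1$, a contradiction.
\end{proof}

\noindent{\bf Edges.}
An {\it edge} of $T_\omega$ is a maximal open arc without branch
points. An axis that meets an edge contains it. The edge is no longer
than the translation length, since $T_\omega$ is not a line. An element
that preserves an edge therefore fixes it or flips it. Given finitely
many orbits of edges, collapse the components of their complement and
subdivide the flipped edges. The result is a minimal simplicial tree.
For a single orbit we call it a {\it splitting dual to $T_\omega$}.
Splittings are considered up to equivariant isomorphism.

\begin{lemma}\label{edges}
At most $2\kappa/\mu+\rank G$ splittings are dual to $T_\omega$.
\end{lemma}

\begin{proof}
Take $m\ge2$ orbits of edges with different dual splittings, and form
the simplicial tree $T'$ as above. Its edge groups are arc stabilizers
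of $T_\omega$. Three edges at a vertex of $T'$ have a convex hull in
$T_\omega$ that contains a tripod. So $T'$ is very small. Consider a
vertex of valence $2$ in $T'$. If its stabilizer did not exchange the
two edges, they would lie in different orbits, as $m\ge2$, and would
give the same dual splitting. So the vertex gives an even leaf of
$T'/G$. This graph has $m$ edges, and the bound follows from
Corollary~\ref{branch} and (\ref{e:leaves}).
\end{proof}

\noindent{\bf Walls.}
We need to detect edges by closed conditions. For a nonempty proper
subset $W\subset G$ and $c>0$, let $Z(W,c)$ be the set of $\omega$ such
that
$$d(\alpha p,\beta p)+d(\alpha'p,\beta'p)-d(\alpha p,\alpha'p)-d(\beta p,\beta'p)\ge2c$$
for all $\alpha,\alpha'\in W$ and $\beta,\beta'\in G\setminus W$. This
set is closed. The condition says that the convex hulls of $Wp$ and
$(G\setminus W)p$ are at distance $\ge c$. If it holds for some $c$, we
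call $W$ a {\it wall} of $\omega$.

\begin{lemma}\label{walls}
A wall $W$ determines a splitting $S(W)$ that is dual to $T_\omega$ for
every $\omega$ having $W$ as a wall. Only countably many subsets of $G$
are walls.
\end{lemma}

\begin{proof}
Let $J$ be the open arc joining the closures of the two hulls. Since
$T_\omega$ is the hull of $Gp$, the arc $J$ has no branch points and
lies in an edge $e$. Two translates of $J$ that meet induce the same
partition of $G$, so they are equal. Collapse the components of the
complement of $GJ$. The oriented edges of the resulting simplicial tree
correspond bijectively to the sets $\gamma W$ and their complements,
and nesting of half-trees corresponds to inclusion. So this tree
depends only on $W$. After subdividing inversions it is the splitting
dual to $e$. Call it $S(W)$.

The set $W$ is recovered from $S(W)$, an oriented edge, and the image
of $p$. The edge groups of $S(W)$ are finitely generated, hence so are
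the vertex groups, and there are only countably many such splittings.
\end{proof}

\begin{lemma}\label{nowall}
Suppose $\omega$ has no wall. Then $T_\omega$ has finite arc
stabilizers. Moreover, for every arc $I\subset T_\omega$, some element
that is hyperbolic in $T_\omega$ shifts a subarc along $I$.
\end{lemma}

\begin{proof}
Call a point {\it special} if it is a branch point or lies in $Gp$. An
open arc without special points would define a wall. So every arc
contains infinitely many special points. They fall into finitely many
orbits by Corollary~\ref{branch}.

Suppose a loxodromic element $u$ fixes an arc. Then it fixes infinitely
many distinct points $\gamma_jx$ of one orbit. Let $e\subset S$ be an
edge of the axis of $u$. Since $\gamma_j^{-1}u\gamma_j\in G_x$, all the
edges $\gamma_j^{-1}e$ lie in $S_{G_x}$. This tree is cofinite by
Proposition~\ref{index} and Lemma~\ref{kappa}(2), and $G_e$ is finite.
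So the $\gamma_j$ lie in finitely many cosets $\gamma G_x$, a
contradiction.

Thus arcs, and hence directions, have finite stabilizers. By
Proposition~\ref{index} there are finitely many orbits of directions at
special points. Orient $I$ and find two distinct special points in its
interior whose forward directions are in the same orbit. An element
taking one direction to the other is as required.
\end{proof}

\section{Closing up a segment}\label{s:closing}

Call $\omega$ {\it relatively free} if it has no wall and every
loxodromic element is hyperbolic in $T_\omega$. This section is devoted
to the following statement. Put $q=\lceil2M\kappa+2\rceil^4$.

\begin{prop}[closing up]\label{closing}
Suppose that the stabilizer in $\Gamma$ of every loxodromic conjugacy
class has dimension $<N$. If $K$ is a closed set of relatively free
ultrafilters, then $\col(K)\le2qN$.
\end{prop}

We first attach a ray to each $g\in\Gamma$. If $\A\ne\emptyset$, fix
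$A\in\A$ and let $Y_g$ be its fixed vertex in $S_g$. If $\A=\emptyset$,
let $Y_g$ be the axis of $h$ in $S_g$. Let $\rho_g$ be the ray that
meets $Y_g$ exactly in its origin and converges to the attracting end
of $h'$. The trees $S_g$ have the same underlying space and the same
orbits, so we can compare these rays in $S$, modulo $G$.

Suppose $\omega$ is relatively free, and define $Y$ and $\rho$ in
$T_\omega$ in the same way. This makes sense because the axes of $h$
and $h'$ overlap in length $\le M\|h\|$ in each $S_g$, and so in
$T_\omega$. We claim that $\rho_g$ converges to $\rho$.

First, $Y_g$ converges to $Y$. For axes this is standard. In the other
case choose $M+1$ elements of $A$. They fix no common edge, so one of
them moves $p_g$ by $2d(p_g,Y_g)$. Thus $Y_g$ has a limit, and this is
the unique point fixed by $A$. Next, choose $y$ on the axis of $h'$
with $d(h'y,Y)>d(y,Y)$, and approximate it by points $y_g$ on the axes
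of $h'$. The same inequality holds for almost all $g$. Then $\rho_g$ is
the shortest segment from $Y_g$ to $h'y_g$ followed by the positive
half of the axis, and the claim follows.

\begin{lemma}[few segments]\label{few}
Let $\omega$ be relatively free and $R>0$. There is $\epsilon>0$ such
that, for almost all $g$, the initial segments of length $\epsilon|g|$
of the rays $\rho_{sg}$, $s\in B_R$, fall into at most $q$ orbits under
$G$.
\end{lemma}

\begin{proof}
Up to translation, $\rho_{sg}$ is the ray $\rho_g^s\subset S_g$
obtained by replacing $A,h,h'$ with their images under $\phi_s^{-1}$.
As above, $\rho^s_g$ converges to a ray $\rho^s\subset T_\omega$. We
sort $B_R$ into at most $q$ classes. For $s,s'$ in one class we show
that suitable translates of $\rho_g^s$ and $\rho_g^{s'}$ share an
initial segment of length at least a fixed multiple of $|g|$. As $B_R$
is finite, this suffices.

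{\it Case 1.} $\A\ne\emptyset$. After translating, all the $\rho_g^s$
start at the vertex $Y_g$ and all the $\rho^s$ start at $Y$. The
stabilizer of $Y$ contains $A$ and has no loxodromic element, so it
equals $A$. By Proposition~\ref{index} there are at most $2M\kappa$
orbits of directions at $Y$. Sort $s$ by the orbit of the initial
direction of $\rho^s$. Two rays in one class share an initial arc after
translation by an element of $A$. Their approximations have exactly the
same origin, so they share an initial segment whose rescaled length has
a positive limit.

{\it Case 2.} $\A=\emptyset$. Now point stabilizers of $T_\omega$ are
finite. By Proposition~\ref{index} there are at most $2M\kappa$ orbits
of branch points, each with at most $2M\kappa+2$ directions. The ray
$\rho^s$ and the oriented axis that it leaves form an infinite tripod
with ordered legs. Sort $s$ by the orbit of the triple of directions at
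its center.

After translation, two tripods in one class have the same center, and
corresponding legs share points $y_1,y_2,y_3$ different from the
center. Approximate these by $y_{j,g}\in S_g$. For each of the two
approximating tripods, $y_{j,g}$ is within $o(|g|)$ of the $j$th leg,
and its distance from the center is comparable to $|g|$. So both
centers are equal to the median of $y_{1,g},y_{2,g},y_{3,g}$. The two
rays thus have exactly the same origin, and we conclude as in Case~1.
\end{proof}

For an arc $I$ of length $|I|$ and $0<\eta<1$, let $C_\eta(I)$ be the
set of elements of $G$ that shift a subarc of length $\eta|I|$ along
$I$. These are the ways of closing up $I$ with a definite overlap.

\begin{lemma}[few closings]\label{few closings}
Suppose $\omega$ has no wall and the arcs $I_g\subset S_g$ converge to
an arc $I\subset T_\omega$. There are $\eta>0$, an integer $b$ and a
loxodromic element $\gamma$ such that, for almost all $g$, the set
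$C_\eta(I_g)$ contains $\gamma$ and has at most $b$ elements.
\end{lemma}

\begin{proof}
Lemma~\ref{nowall} gives a loxodromic $\gamma$ that shifts a subarc
along $I$. So for some $\eta$ we have $\gamma\in C_\eta(I_g)$ for
almost all $g$.

{\bf Claim.} There is $\theta>0$ such that, for almost all $g$, every
loxodromic $u\in C_{\eta/2}(I_g)$ has $\|u\|>\theta|I_g|$ in $S_g$.

Otherwise there are loxodromic elements $u_g$ with $\|u_g\|=o(|g|)$
whose axes contain subarcs $J_g\subset I_g$ of length $\eta|I_g|/2$.
These converge to an arc $J\subset I$. Let $\delta$ be hyperbolic in
$T_\omega$ and shift a subarc along $J$. The length of
$J_g\cap\delta J_g$ is comparable to $|g|$. By Lemma~\ref{periodic},
$\delta$ and $u_g$ have the same axis for almost all $g$, so
$u_g\in E(\delta)$. But then
$\|u_g\|\ge\|\delta\|/[E(\delta):\langle\delta\rangle]$ in $S_g$, and
$\|\delta\|$ is comparable to $|g|$. This proves the claim.

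We may take $\theta\le\eta/2$. Fix $g$ as in the claim and identify
$I_g$ with $[0,1]$. For each $\alpha\in C_\eta(I_g)$ choose
$x_\alpha,y_\alpha$ so that $\alpha$ shifts
$[x_\alpha,x_\alpha+\eta]$ onto $[y_\alpha,y_\alpha+\eta]$. Suppose
$|x_\alpha-x_\beta|\le\theta/2$ and $|y_\alpha-y_\beta|\le\theta/2$.
Then $\beta^{-1}\alpha$ shifts
$[x_\alpha+\theta/2,\,x_\alpha+\eta-\theta/2]$ along $I_g$ by at most
$\theta$. By the claim it fixes this arc. Given $\alpha$, that leaves
at most $M$ choices of $\beta$. Cutting the unit square into small
squares, we get $|C_\eta(I_g)|\le M\lceil2/\theta\rceil^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{closing}]
We verify the hypotheses of Proposition~\ref{labels}(labels). Fix $R$.
The conclusion of Lemma~\ref{few} persists when $\epsilon$ decreases.
By compactness of $K$, it holds with a single $\epsilon$ for all $g$ in
a neighborhood $X$ of $K$. Choose $L>1$ with $1/L\le|sg|/|g|\le L$ for
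all $s\in B_R$ and all $g$. Let $\ell(g)$ be the largest number of the
form $L^{3j}$, $j\in\Z$, not exceeding $\epsilon|g|/L$. Let $I_g$ be
the initial segment of $\rho_g$ of length $\ell(g)$, and let
$\lambda(g)$ be its $G$-orbit in $S$.

On $B_Rg$ the function $\ell$ takes at most two values, both at most
$\epsilon|g|$. So for $g\in X$ there are at most $2q$ labels on $B_Rg$.
This is (i).

For each $\omega\in K$ the arcs $I_g$ converge to an initial arc of
$\rho$, since $\ell(g)/|g|$ lies between $\epsilon/L^4$ and
$\epsilon/L$. Apply Lemma~\ref{few closings} and use compactness again.
After shrinking $X$, we have $X=X_1\cup\dots\cup X_m$, where the
conclusion of that lemma holds on $X_i$ with data
$\eta_i,b_i,\gamma_i$. Suppose $g\in X_i$ is labeled by the orbit of
$I\subset S$. For the original action on $S$, the set $C_{\eta_i}(I)$
has at most $b_i$ elements, and one of them represents the class
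$g^{-1}[\gamma_i]$. So the elements of $X_i$ with this label lie in at
most $b_i$ right cosets of the stabilizer of $[\gamma_i]$. This is
(ii).
\end{proof}

\section{Stabilizers}\label{s:stab}

Say that a finite splitting has {\it size $\le a$}, where $a\ge1$, if
$a$ bounds the rank of $A$ and the dimensions of $A$ and $\Inn(A)$ for
all $A\in\A$. Its {\it complexity} is the pair $(\kappa,-k)$, where $k$
is the number of conjugacy classes in $\A$. Complexities are ordered
lexicographically. For fixed $M$, each has finitely many predecessors
by Lemma~\ref{kappa}.

\begin{convention}[Bounded]
In this section and in the proof of Theorem~\ref{technical}, a quantity
is {\it bounded} if it has a finite upper bound depending only on $M$,
$a$ and the complexity.
\end{convention}

\begin{thm}\label{technical}
If $G$ has a finite splitting of size $\le a$ with peripheral family
$\A$, then $\asdim\Ot(G,\A)$ is bounded.
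\end{thm}

The proof is by induction on complexity, for all $G$ and all $a$ at
once. If $\kappa\le0$ then $G$ is virtually cyclic or belongs to $\A$,
and $\Gamma=\Ot(G,\A)$ is finite. So assume that $\kappa>0$ and that
the theorem holds in smaller complexity.

Let $H$ be $G$ or a point group. Its rank is bounded by
Corollary~\ref{point} and Lemma~\ref{kappa}(4). We have
$\asdim H\le\asdim G\le a+1$. Also $\asdim\Inn(H)\le a+1$, since $H$
belongs to $\A$, is virtually cyclic, or has finite center. If $H$ is a
point group, then $\asdim\Ot(H,\A|H)$ is bounded by
Corollary~\ref{point} and induction.

\begin{prop}\label{stabilizers}
There is a bounded $N$ such that the stabilizer in $\Gamma$ of each of
the following has dimension $<N$:
\begin{enumerate}[(1)]
\item a loxodromic conjugacy class;
\item the conjugacy class of a point group containing a loxodromic
element;
\item a splitting dual to some $T_\omega$.
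\end{enumerate}
\end{prop}

\begin{proof}
(1): Let $c$ be loxodromic, and let $\PP$ consist of $\A$ and the
conjugates of $E(c)$. Since $\Out(E(c))$ is finite, the stabilizer of
$[c]$ is virtually contained in $\Ot(G,\PP)$. Let $S'$ be a
Stallings--Dunwoody splitting relative to $\PP$, with peripheral family
$\B$ and complexity $(\kappa',-k')$. Each $B\in\B$ is $G$ or a point
group, so $S'$ has bounded size. We will bound the right side of
(\ref{e:reduce}) independently of $c$.

We claim that $S'$ has smaller complexity than $S$. If $S'$ is a point
then $\kappa'=0$. Otherwise (\ref{e:simplicial}) gives
$\kappa'+\sum_{[B]}\kappa(B)\le\kappa$. So $\kappa'\le\kappa$, and
equality forces every $B$ to be elementary. In that case $\B$ contains
$\A$ as well as a group containing $c$, so $k'>k$. This proves the
claim. Hence $k'$ and $\asdim\Ot(G,\B)$ are bounded.

Now let $B\in\B$ be nonelementary, and let $\Lambda$ be given by
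Theorem~\ref{jsj} for $(B,\PP|B)$. Apply (\ref{e:simplicial}) to its
Bass--Serre tree, with $(B,S_B)$ in place of $(G,S)$. We get
$$\sum_{w\in V_0}\kappa(B_w)\le\kappa(B)\le\kappa,$$
and this also holds if $\Lambda$ is a point. Each term is at least
$\mu$, so $|V_0|$ is bounded.

If $w$ is a QH vertex, $B_w$ acts cofinitely on $S_{B_w}$ with finite
edge groups and virtually cyclic vertex groups. By
Lemma~\ref{kappa}(1) its rational Euler characteristic is
$-\kappa(B_w)$. So $|\chi(\Sigma_w)|\le M\kappa$, and the isotropy
groups of $\Sigma_w$ have order $\le M$. Only finitely many orbifolds
satisfy these conditions. Thus the first sum in (\ref{e:oneended}) is
bounded.

For the second sum recall that $\asdim\TT_v\le a\deg v$. We have
$$\sum_{v\in V_1}(\deg v-1)=|V_0|-1+b_1(\Lambda),$$
which is bounded by (\ref{e:leaves}). This takes care of the vertices
of degree $\ge2$. At most $k$ leaves in $V_1$ have their group in $\A$.
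At any other leaf $v\in V_1$, with edge $e$, the group $B_v$ has two
ends. If $B_v$ preserves both ends then $Z(B_v)$ has finite index in
it. If $B_e$ exchanges them then $Z_{B_v}(B_e)$ is finite. In both
cases $\TT_v$ is finite. The remaining leaves are even, and their
number is bounded by (\ref{e:leaves}).

(2): By Lemma~\ref{restrict} the stabilizer of $[H]$ maps to
$\Ot(H,\A|H)$, whose dimension is bounded. The kernel fixes a
loxodromic class, so (1) applies to it.

(3): Let $\Delta$ be the stabilizer of a dual splitting $S'$. It
preserves the conjugacy class of the edge group. If this group is
infinite, it is virtually cyclic and contains a loxodromic element.
Then a finite index subgroup of $\Delta$ fixes a loxodromic class, and
we use (1).

Suppose the edge group is finite. The infinite vertex groups are then
point groups. The tree $S'$ is minimal and is not a line, so the
preimage of $\Delta$ in $\Aut(G)$ acts on it, extending the action of
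$G$. Let $\Delta_e$ be the stabilizer of an oriented edge $e=[v,w]$.
The map $\Delta_e\to\Delta$ has finite kernel and image of index
$\le2$, so it suffices to bound $\asdim\Delta_e$.

The image of $\Delta_e$ in $\Aut(G_v)$ has bounded dimension. Indeed,
either $G_v$ is finite, or the image maps to $\Ot(G_v,\A|G_v)$ with
kernel in $\Inn(G_v)$. The same holds at $w$. If $S'$ is an amalgam,
$\Delta_e$ embeds in $\Aut(G_v)\times\Aut(G_w)$ and we are done.
Otherwise $G$ is generated by $G_v$ and an element $t$ with $tv=w$.
Every $\phi\in\Delta_e$ satisfies $\phi(t)v=w$. So
$\phi\mapsto t^{-1}\phi(t)$ embeds the kernel of
$\Delta_e\to\Aut(G_v)$ in $G_v$, whose dimension is bounded.
\end{proof}

\section{Finite dimension}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{technical}]
We continue the induction, with $N$ as in
Proposition~\ref{stabilizers}. For $t\in\mu\Z\cap[0,\kappa]$, let
$\Omega_t$ be the set of $\omega$ without walls such that $\kappa(H)<t$
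for every point stabilizer $H$ of $T_\omega$ containing a loxodromic
element. Such an $H$ is a point group by Lemma~\ref{nowall}. By
Corollary~\ref{point}(1), $\Omega_0$ is the set of relatively free
ultrafilters and $\Omega_\kappa$ is the set of all ultrafilters without
walls.

{\bf Claim.} Every closed $K\subset\Omega_t$ satisfies
$\col(K)\le2qN+2M\kappa N\,t/\mu$.

For $t=0$ this is Proposition~\ref{closing}(closing up). Assume it for
$t$, and let $K\subset\Omega_{t+\mu}$ be closed. Consider the groups
$H$ with $\kappa(H)=t$ that contain a loxodromic element and are point
stabilizers in $T_\omega$ for some $\omega\in K$. They are finitely
generated, so there are countably many. For each of them the set
$$K_H=\{\omega\in K\mid\text{every element of $H$ is elliptic in $T_\omega$}\}$$
is closed. If $\omega\in K_H$, then $H$ lies in a point stabilizer $H'$
of $T_\omega$, and $\kappa(H')\le t$. By Corollary~\ref{point}(3),
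$H'=H$. Thus if $\omega$ and $s\omega$ are both in $K_H$, then
$s^{-1}[H]$ is the class of an infinite point stabilizer of $T_\omega$.
Corollaries~\ref{point}(1) and~\ref{orbit} give
$\col(K_H)\le2M\kappa N$. A closed subset of $K$ that misses every
$K_H$ lies in $\Omega_t$. The claim follows from
Proposition~\ref{addition}(addition).

Now consider the countably many closed sets $Z(W,1/m)$, where $W$ is a
wall and $m$ is a positive integer. If $\omega$ and $s\omega$ both lie
in $Z(W,1/m)$, then $s^{-1}S(W)$ is dual to $T_\omega$ by
Lemma~\ref{walls}. Lemma~\ref{edges} and Corollary~\ref{orbit} give
$\col(Z(W,1/m))\le(2\kappa/\mu+\rank G)N$. A closed set that misses all
of these lies in $\Omega_\kappa$. One more application of
Proposition~\ref{addition} yields
$$\asdim\Gamma+1=\col(\beta\Gamma)\le
\Big(2q+\frac{2M\kappa^2+2\kappa}{\mu}+\rank G\Big)N,$$
which is bounded.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
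By \cite{O1}, $G$ has finite dimension. Take a Stallings--Dunwoody
splitting relative to $\PP$, with peripheral family $\B$. Each $B\in\B$
is finitely generated and has finite dimension. So does $\Inn(B)$,
because $B$ belongs to $\PP$, is virtually cyclic, or has finite
center. The first term on the right of (\ref{e:reduce}) is therefore
finite by Theorem~\ref{technical}, and the others are finite by
(\ref{e:oneended}). For the second statement, $\Ot(G,\PP)$ is the
kernel of the restriction map
$\Out(G,\PP)\to\prod_{[P]\subset\PP}\Out(P)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:examples}]
In each case $\Inn(G)$ has finite dimension, so it suffices to treat
$\Out(G)$.

(1): The finite subgroups of a hyperbolic group have bounded order.
Take $\PP=\emptyset$.

(2): We may discard the virtually cyclic peripheral subgroups
\cite{O3}. The remaining ones are exactly the maximal virtually
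polycyclic subgroups that are not virtually cyclic, so $\Out(G,\PP)$
has finite index in $\Out(G)$. Finite subgroups have bounded order in
each $P$, hence in $G$ \cite[Lemma~3.1]{GL1}. The groups $P$ and
$\Inn(P)$ are virtually polycyclic, so they have finite dimension. The
group $\Out(P)$ embeds in some $GL_n(\Z)$ \cite{We}, which has finite
dimension \cite{Ji}. The Main Theorem applies.

(3): We use the induction of \cite{BGH} on the number of vertices of
the defining graph. Right-angled Artin groups are torsion-free, and
they have finite dimension because they are iterated HNN extensions.
The quotient of one by its center is again a right-angled Artin group.

If the graph is disconnected then $G=G_1*\dots*G_k*F$, where $F$ is
free and the $G_i$ are one-ended right-angled Artin groups on smaller
graphs. The group $G$ is hyperbolic relative to the $G_i$, and
$\Out(G)$ permutes their conjugacy classes. Apply the Main Theorem and
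the inductive hypothesis.

If $G$ has nontrivial center then $G=\Z^m\times G'$, where $G'$ is
centerless and has a smaller graph. The group $\Out(G)$ maps to
$GL_m(\Z)\times\Out(G')$ with kernel $\mathrm{Hom}(G',\Z^m)$, so it has
finite dimension.

Finally, suppose the graph is connected and $G$ is centerless. Charney
and Vogtmann \cite[Section~4]{CV} construct a homomorphism from a
finite index subgroup of $\Out(G)$ to a finite product of outer
automorphism groups of right-angled Artin groups on smaller graphs, and
show that its kernel is free abelian of finite rank. This completes the
induction.
\end{proof}

\end{document}
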